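\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\cB{\mathcal{B}}
\def\cO{\mathcal{O}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aff}{Aff}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}{Notation}

\numberwithin{equation}{section}

\begin{document}

\title{The Lefschetz property for stable map spaces in positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Lefschetz hyperplane theorem for spaces of stable maps of positive genus to complete intersections of index at least three. It holds in a range independent of the degree of the maps, and for hypersurfaces this range is optimal up to a constant depending only on the genus.
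\end{abstract}
\maketitle

\section*{Introduction}

The spaces of stable maps $\ol{M}_{g,m}(X,d)$ have been studied mostly through their virtual classes, and for $g>0$ little is known about their topology. Already for $X=\PP^n$ they have components of many dimensions and arbitrarily bad singularities (\cite{vakil}). Kim and Pandharipande proved that they are connected whenever $X$ is a rational homogeneous space (\cite{kimpan}). For hypersurfaces and complete intersections, most results concern rational curves: \cite{debman}, \cite{hrs}, \cite{riedlyang}, \cite{brosaw}.

Let $X\subset\PP^n$ be the zero set of $c$ forms of degrees $k_1,\dots,k_c$. Then $\ol{M}_{g,m}(X,d)$ is closed in $\ol{M}_{g,m}(\PP^n,d)$, and it is natural to ask in which degrees the restriction map
$$H^i(\ol{M}_{g,m}(\PP^n,d),\QQ)\to H^i(\ol{M}_{g,m}(X,d),\QQ)$$
is an isomorphism. For constant maps the answer is the Lefschetz hyperplane theorem. For lines it is a theorem of Debarre and Manivel (\cite{debman}). The case $i=0$ asks whether the connectedness theorem of \cite{kimpan} extends to $X$.

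We answer this question in positive genus. Assume $\sum k_i\leq n-2$. We show that restriction is an isomorphism below an explicit degree which depends on neither $d$ nor $m$ (Theorem \ref{main}). No smoothness or generality is required of $X$. For a hypersurface of degree $k$, the range includes all
$$i<\min\{n-3,\ 3n-(g+2)k+g-1\}.$$
The second term reflects an actual obstruction, which comes from plane curves of genus $g$ and degree $g+2$. Using these curves we show that the range is optimal up to an additive error $O(g^2)$ (Theorem \ref{sharp} and Corollary \ref{optimal}). In particular, for $g\geq 2$ connectedness has a threshold near $k=3n/(g+2)$. In genus two, for instance, and for $8\leq k\leq n-2$, all the spaces $\ol{M}_{2,m}(X,d)$ are connected if $4k\leq 3n$, while for $4k\geq 3n+9$ there is a smooth $X$ with $\ol{M}_{2,0}(X,4)$ disconnected. We do not determine the exact constant, and we do not treat $\sum k_i>n-2$.

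The closest earlier result in positive genus is due to Hase-Liu (\cite{haseliu}). By the circle method, he shows that spaces of maps of large degree from smooth curves to a smooth hypersurface are irreducible, provided $n$ is exponentially large in $k$. This does not control the other components of $\ol{M}_{g,m}(X,d)$, nor maps of small degree. The method of \cite{debman} rests on writing the space of lines as the zero locus of a section of a vector bundle on a smooth variety. In positive genus the ambient space is singular and the corresponding sheaf is not locally free, a difficulty familiar from Gromov--Witten theory (\cite{lizinger}).

Our proof has two ingredients. The first is a stratification. We fix a nodal curve and a line bundle on it, and regard maps to $\PP^n$ as tuples of sections without common zeros. The tuples with common zeros are stratified by spaces of the same kind for simpler curves. Induction on common zeros goes back to Segal (\cite{segal}), and spaces of tuples of sections were compared with genus zero stable maps in \cite{givental} and \cite{mustata}.

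The second ingredient is the classical proof of the Lefschetz theorem by affine covers and Artin vanishing. It shows that the compactly supported cohomology of a complement vanishes in low degrees. Such a statement can be checked stratum by stratum and fiber by fiber, so the singularities of $\ol{M}_{g,m}(\PP^n,d)$ play no role. The difficulty lies in the automorphisms of unstable rational components. Dividing by them lowers the vanishing range, by an amount which is unbounded as $d$ grows. Proposition \ref{key} shows that each such component gives back what it costs.

\section{A stratification by base loci}

We work over $\CC$ and fix an integer $g\geq 1$.

\begin{notation}
Let $F=(F_1,\dots,F_c)$ be forms on $\PP^n$ of positive degrees $k_1,\dots,k_c$, with zero set $X$. Put
$$K=\sum_i k_i,\qquad N=n-c,\qquad \iota=n+1-K.$$
If $X$ is a smooth complete intersection, then $N$ is its dimension and $\iota$ is its index. We assume throughout that $\iota\geq 3$. For $r\geq 0$ let
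$$\delta_r=n(r+1)-\sum_{i=1}^c\min\left\{\binom{r+k_i}{k_i},\ k_ir+1+(k_i-1)g\right\},$$
and define
$$\rho=\min\{N-2,\ \delta_0,\ \delta_1,\ \delta_2,\dots\}.$$
We have $\delta_0=N$, $\delta_1=N+\iota-1$ and $\delta_r\geq N+(\iota-1)r-(K-c)g$. Hence the minimum exists, and
\begin{equation}\label{simple}
\rho\geq\min\{N-2,\ 3n-2K-c-(K-c)g\}.
\end{equation}
For a tuple $s=(s_0,\dots,s_n)$ of sections of a line bundle, $F(s)=0$ means that all the sections $F_i(s)$ vanish identically, and $F(s)\neq 0$ means that at least one does not.
\end{notation}

\subsection{Framed curves}

\begin{definition}
A \emph{framed curve} $\Gamma=(C,L,\cB)$ consists of:
\begin{enumerate}
\item a nonempty projective nodal curve $C$, each connected component of which has arithmetic genus at most $g$;
\item a line bundle $L$ on $C$;
\item a set $\cB$ of irreducible components of $C$, called \emph{bridges}. Each bridge is isomorphic to $\PP^1$, has positive $L$-degree, and comes with two distinct points, its \emph{ends}, which include all the nodes of $C$ lying on it.
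\end{enumerate}
Remove from $C$ all points of the bridges other than their ends. The connected components of what remains are the \emph{vertices} of $\Gamma$. Each is a connected nodal curve or a point. Their number is denoted by $v(\Gamma)$.
\end{definition}

Consider the group of automorphisms of $(C,L)$ which fix the vertices pointwise and preserve each bridge. Let $\TT=\TT(\Gamma)$ be its identity component. It acts on the restriction of $L$ to a vertex $v$ through a character $\chi_v$.

\begin{lemma}\label{torus}
Any collection of sections of $L$ over the vertices extends to $C$. The group $\TT$ is a torus, and $(\chi_v)_v:\TT\to(\CC^*)^{v(\Gamma)}$ is an isogeny.
\end{lemma}

\begin{proof}
On a bridge of degree $e\geq 1$, choose a coordinate $z$ with the ends at $0$ and $\infty$. Sections of $L$ are polynomials of degree at most $e$. Their values at the ends are the coefficients of $1$ and $z^e$, which can be prescribed independently. The automorphisms of the bridge and its line bundle which fix the ends are given by $p(z)\mapsto a\,p(bz)$. They act on the fibers at the ends by $a$ and $ab^e$. So any scalars on the vertices extend to an automorphism of $(C,L)$, in finitely many ways.
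\end{proof}

\subsection{Removing a base locus}

Let $W\subset H^0(C,L)$ be a nonzero subspace. A \emph{base point} of $W$ is a point of $C$ at which all its sections vanish. The \emph{base locus} $\Delta$ of $W$ consists of the set of irreducible components on which $W$ vanishes identically, together with the divisor $E$ of common zeros of $W$ on the normalization of the other components. The base locus of a tuple of sections is that of its span.

Let $C_\Delta$ be obtained from $C$ by deleting the components on which $W$ vanishes, and normalizing the remaining nodes which are base points. Its connected components have arithmetic genus at most $g$, and $E$ lies in its smooth locus. Put $L_\Delta=L|_{C_\Delta}(-E)$. This line bundle is generated by $W$.

Extension by zero identifies $H^0(C_\Delta,L_\Delta)$ with the space of all sections of $L$ vanishing on the deleted components and along $E$. It also embeds $H^0(C_\Delta,L_\Delta^k)$ in $H^0(C,L^k)$ for $k\geq 1$, compatibly with products. Thus tuples of sections of $L$ with base locus $\Delta$ are the same as tuples of sections of $L_\Delta$ without common zeros, and the condition $F(s)=0$ has the same meaning on both curves.

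We define a framed curve $\Gamma_\Delta=(C_\Delta,L_\Delta,\cB_\Delta)$. Its bridges are those bridges of $\Gamma$ which have no base points apart from their ends, and on which $L_\Delta$ has positive degree.

\begin{lemma}\label{orbit}
Suppose that every vertex of $\Gamma$ contains a point which is not a base point. Then the $\TT(\Gamma)$-orbit of $\Delta$ has dimension at least $v(\Gamma)-v(\Gamma_\Delta)$.
\end{lemma}

\begin{proof}
Let $H$ be the identity component of the stabilizer of $\Delta$. It acts on $(C_\Delta,L_\Delta)$. Let $R$ be an irreducible component of $C_\Delta$ which is not in $\cB_\Delta$. If $R\notin\cB$, or if $R\in\cB$ has a base point other than its ends, then $H$ fixes $R$ pointwise. Otherwise $R\cong\PP^1$ and $L_\Delta$ has degree zero on it. In all cases $H$ acts by one and the same character on the fibers of $L_\Delta$ at all the fixed points in $R$. Since the nodes are fixed, this attaches a single character of $H$ to each vertex of $\Gamma_\Delta$.

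Now let $v$ be a vertex of $\Gamma$, and let $x\in v$ be a point which is not a base point. It lies in a vertex of $\Gamma_\Delta$, and $L_\Delta=L$ near $x$. So $\chi_v|_H$ is the character attached to that vertex. Hence there are at most $v(\Gamma_\Delta)$ distinct characters among the $\chi_v|_H$. By Lemma \ref{torus}, $\dim H\leq v(\Gamma_\Delta)$ and $\dim\TT(\Gamma)=v(\Gamma)$.
\end{proof}

\begin{notation}
We write $W^{(k)}$ for the image of $\mathrm{Sym}^kW$ in $H^0(C,L^k)$, and we set $h(W)=\sum_i\dim W^{(k_i)}$. On the vector space $W^{\oplus(n+1)}$, the condition $F(s)=0$ is given by $h(W)$ equations.
\end{notation}

\begin{lemma}\label{count}
Assume $\rho\geq 0$. Let $W\neq 0$ have base locus $\Delta$, and suppose that $W=H^0(C_\Delta,L_\Delta)$. Then $n\dim W-h(W)\geq\rho$.
\end{lemma}

\begin{proof}
The left side is additive over the connected components of $C_\Delta$. As $\rho\geq 0$, we may assume that $C_\Delta$ is connected. Let $\dim W=r+1$. By Riemann--Roch, $\deg L_\Delta\leq r+g$. Since $L_\Delta$ is globally generated, a general section has a zero scheme of finite length $\deg L_\Delta$. Multiplication by this section gives $h^0(L_\Delta^j)\leq h^0(L_\Delta^{j-1})+r+g$ for all $j$. Therefore
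$$\dim W^{(k)}\leq r+1+(k-1)(r+g)=kr+1+(k-1)g.$$
Also $\dim W^{(k)}\leq\binom{r+k}{k}$. Thus $n\dim W-h(W)\geq\delta_r\geq\rho$.
\end{proof}

\section{Compactly supported cohomology in low degrees}

All cohomology is taken with rational coefficients. A \emph{space} is a separated algebraic space of finite type over $\CC$, with its classical topology. The facts in this section are standard, and \cite{dimca} is a reference for the sheaf theory.

\begin{definition}
For a space $Z$, let $\nu(Z)$ be the least $i$ such that $H^i_c(Z)\neq 0$. We set $\nu(\emptyset)=\infty$.
\end{definition}

\begin{lemma}\label{formal}
Let $Z$ be a space.
\begin{enumerate}
\item If $Z$ is partitioned into finitely many locally closed subsets $Z_\alpha$, then $\nu(Z)\geq\min_\alpha\nu(Z_\alpha)$.
\item For a morphism $p:Z\to Y$ with fibers $Z_y$, we have $\nu(Z)\geq\min_y\nu(Z_y)$. If all the sheaves $R^qp_!\QQ$ are constant, then $\nu(Z)\geq\nu(Y)+\min_y\nu(Z_y)$.
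\item Let $(Z_v)_{v\in V}$ be finitely many closed subsets. Put $Z_S=\bigcap_{v\in S}Z_v$ and $Z_\emptyset=Z$. Then
$$\nu\Big(Z\setminus\bigcup_vZ_v\Big)\geq\min_{S\subset V}\big(\nu(Z_S)+|S|\big).$$
\item Let $(O_j)_{j\in I}$ be a finite open cover of $Z$. Put $O_J=\bigcap_{j\in J}O_j$. Then
$$\nu(Z)\geq\min_{\emptyset\neq J\subset I}\big(\nu(O_J)-|J|+1\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (3) follow by induction from the exact sequence
\begin{equation}\label{pair}
\cdots\to H^i_c(Z\setminus Z')\to H^i_c(Z)\to H^i_c(Z')\to H^{i+1}_c(Z\setminus Z')\to\cdots
\end{equation}
of a closed subset $Z'$. Part (2) follows from the Leray spectral sequence, as the stalk of $R^qp_!\QQ$ at $y$ is $H^q_c(Z_y)$. Part (4) follows by induction from the Mayer--Vietoris sequence.
\end{proof}

We will use Artin vanishing in the following form: a local system on a smooth affine variety of dimension $a$ has no compactly supported cohomology in degrees less than $a$.

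\begin{lemma}\label{equations}
Let $Z\subset\CC^a$ be the set where $h$ given polynomials vanish and where, for each $j$ in a finite set $J$, at least one of $h_j$ given polynomials does not vanish. Then
$$\nu(Z)\geq a-h-\sum_{j\in J}(h_j-1).$$
\end{lemma}

\begin{proof}
By Lemma \ref{formal}(4), applied once for each $j$, we may assume that all $h_j=1$. Then $Z$ is the zero set of $h$ functions on a principal open subset $Y\subset\CC^a$. We have $\nu(Y)\geq a$. The complement $Y\setminus Z$ is a union of $h$ principal open subsets, so $\nu(Y\setminus Z)\geq a-h+1$ by Lemma \ref{formal}(4). Now apply \eqref{pair}.
\end{proof}

\begin{lemma}\label{groups}
Let $Z$ be a space.
\begin{enumerate}
\item If a connected linear algebraic group $A$ acts properly on $Z$, then $\nu(Z)=\nu(Z/A)+\nu(A)$.
\item If $p:Z\to Y$ is a morphism to a variety, equivariant for a torus $\TT$, then
$$\nu(Z)\geq\min_{y\in Y}\big(\nu(Z_y)+\dim\TT y\big).$$
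\end{enumerate}
\end{lemma}

\begin{proof}
(1) The stabilizers are finite, so the stack $[Z/A]$ has the same rational compactly supported cohomology as $Z/A$. The map $Z\to[Z/A]$ is a torsor under a connected group. Its Leray spectral sequence therefore has $E_2^{p,q}=H^p_c(Z/A)\otimes H^q_c(A)$. The term with $p=\nu(Z/A)$ and $q=\nu(A)$ survives, and all terms of lower total degree vanish.

(2) By the generic slice theorem for torus actions (\cite{thomason}, Proposition 4.10) and noetherian induction, $Y$ has a finite partition into invariant locally closed subsets of the form $\TT/H\times Y'$, with trivial action on $Y'$. By Lemma \ref{formal}(1) and (2), we may assume that $Y=\TT/H$. Then $p$ is a fiber bundle, so the $R^qp_!\QQ$ are local systems on the smooth affine variety $Y$. Apply Artin vanishing to them.
\end{proof}

Let $\Aff$ be the group of affine transformations of $\CC$. As a variety it is $\CC^*\times\CC$. Thus $\nu(\Aff)=3$, while $\nu(\TT)=\dim\TT$ for a torus.

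\section{The restriction map in cohomology}

We first estimate $\nu$ for spaces of tuples of sections on a fixed curve, before dividing by any automorphisms.

\begin{notation}
For a framed curve $\Gamma=(C,L,\cB)$, let $B(\Gamma)$ be the set of tuples $s\in H^0(C,L)^{\oplus(n+1)}$ without common zeros. Put
$$Z(\Gamma)=\{s\in B(\Gamma):F(s)=0\},\qquad U(\Gamma,\emptyset)=B(\Gamma)\setminus Z(\Gamma).$$

A \emph{set of tails} on $\Gamma$ is a finite set $J$ together with, for each $j\in J$, an integer $e_j\geq 1$, a smooth point $p_j$ of $C$ lying in a vertex, and a trivialization of $L$ at $p_j$. For $J\neq\emptyset$, let $U(\Gamma,J)$ be the set of all $(s,(u_j)_{j\in J})$ such that:
\begin{enumerate}
\item $s\in Z(\Gamma)$;
\item $u_j\in\CC[z]^{\oplus(n+1)}$ has degree at most $e_j$, and its coefficient of $z^{e_j}$ is $s(p_j)$;
\item the entries of $u_j$ have no common zero, and $F(u_j)\neq 0$.
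\end{enumerate}
So $U(\Gamma,J)$ describes maps which send $C$ into $X$, but send none of the rational tails attached at the points $p_j$ into $X$.
\end{notation}

\begin{proposition}\label{key}
Assume $\rho\geq 0$. For every framed curve $\Gamma$ and every set of tails $J$ on it,
$$\nu(U(\Gamma,J))\geq\rho+v(\Gamma)+\max\{1,4|J|\}.$$
\end{proposition}

\begin{proof}
We begin with two simple estimates. By Lemma \ref{torus}, $\TT(\Gamma)$ acts on $Z(\Gamma)$ with finite stabilizers. Lemma \ref{groups}(2), applied to the identity map, gives
\begin{equation}\label{trivial}
\nu(Z(\Gamma))\geq v(\Gamma).
\end{equation}
Next, let $\Phi_e$ be the set of $u\in\CC[z]^{\oplus(n+1)}$ of degree less than $e$ with $F(u)\neq 0$. The polynomials $F_i(u)$ have $K(e-1)+c$ coefficients in all. By Lemma \ref{equations},
\begin{equation}\label{detached}
\nu(\Phi_e)\geq(n+1)e-K(e-1)-c+1=\iota(e-1)+N+2\geq\rho+4.
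\end{equation}

We now argue by induction on $h^0(C,L)+\sum_je_j$. We may assume that $L$ is globally generated, since otherwise $U=U(\Gamma,J)$ is empty. Let $Y$ be defined by the same conditions as $U$, except that $s$ and the $u_j$ are allowed to have common zeros. Let $U^+\subset Y$ be the open subset where $s$ does not vanish identically on any vertex. Then $U$ is open in $U^+$. By \eqref{pair}, it suffices to prove the required bound for $U^+$ and for $U^+\setminus U$.

\textbf{Part I: The space $U^+$.} For a set $S$ of vertices, let $Y_S\subset Y$ be the closed subset where $s$ vanishes on all the vertices in $S$. By Lemma \ref{formal}(3), we must show that
$$\nu(Y_S)\geq\rho+v(\Gamma)-|S|+\max\{1,4|J|\}.$$
Let $W\subset H^0(C,L)$ be the space of sections vanishing on the vertices in $S$, and let $w=\dim W$. Every vertex carries a nonzero section of $L$, so Lemma \ref{torus} gives $w\geq v(\Gamma)-|S|$. It is therefore enough to prove
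\begin{equation}\label{goal}
\nu(Y_S)\geq\rho+w+\max\{1,4|J|\}.
\end{equation}

Suppose first that $W=0$. If $J=\emptyset$, then $Y_S$ is empty. Otherwise $Y_S=\prod_j\Phi_{e_j}$, and \eqref{goal} follows from \eqref{detached}.

Suppose now that $W\neq 0$, with base locus $\Delta$. Every section of $L$ vanishing along $\Delta$ vanishes on the vertices in $S$. So $W=H^0(C_\Delta,L_\Delta)$, and Lemma \ref{count} gives
$$(n+1)w-h(W)\geq\rho+w.$$
If $J=\emptyset$, then $Y_S$ is the complement in $W^{\oplus(n+1)}$ of the zero set of $h(W)$ polynomials, and \eqref{goal} follows from Lemma \ref{equations}.

If $J\neq\emptyset$, then $Y_S$ lies in an affine space of dimension $(n+1)(w+\sum_je_j)$, with coordinates given by $s$ and the lower coefficients of the $u_j$. The condition $F(s)=0$ consists of $h(W)$ equations. It forces the coefficient of $z^{k_ie_j}$ in $F_i(u_j)$ to vanish, because this coefficient is $F_i(s(p_j))$. So $F(u_j)\neq 0$ says that one of the remaining $Ke_j$ coefficients is nonzero. By Lemma \ref{equations},
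$$\nu(Y_S)\geq(n+1)w-h(W)+\sum_j(\iota e_j+1)\geq\rho+w+4|J|.$$
The last step uses $\iota\geq 3$.

\textbf{Part II: The complement $U^+\setminus U$.} The torus $\TT=\TT(\Gamma)$ acts on $U^+$ and preserves $U$, if we let it multiply $u_j$ by the character of the vertex containing $p_j$. Partition $U^+\setminus U$ according to the components on which $s$ vanishes, and the degree of the divisor of common zeros of $s$ on the normalization of each other component. There are finitely many pieces, and they are locally closed and invariant. On each piece, the base locus $\Delta$ of $s$ defines an equivariant morphism to a product of symmetric powers of smooth curves. By Lemmas \ref{formal}(1), \ref{groups}(2) and \ref{orbit}, it suffices to show that each nonempty fiber $P_\Delta$ satisfies
\begin{equation}\label{fiber}
\nu(P_\Delta)\geq\rho+v(\Gamma_\Delta)+\max\{1,4|J|\}.
\end{equation}
Since $L$ is globally generated, $h^0(C_\Delta,L_\Delta)<h^0(C,L)$ whenever $\Delta$ is nonempty.

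If $J=\emptyset$, then $\Delta$ is nonempty and $P_\Delta=U(\Gamma_\Delta,\emptyset)$. So \eqref{fiber} holds by induction.

Let $J\neq\emptyset$. Write $J=J'\sqcup J''$, where $j\in J''$ if and only if $p_j$ is a base point. For $j\in J''$ the tuple $u_j$ is an arbitrary element of $\Phi_{e_j}$, independently of $s$. Thus
$$P_\Delta=P'\times\prod_{j\in J''}\Phi_{e_j},$$
where $P'$ parametrizes $(s,(u_j)_{j\in J'})$. If $J'=\emptyset$, then $P'=Z(\Gamma_\Delta)$, and \eqref{fiber} follows from \eqref{trivial} and \eqref{detached}.

If $J'\neq\emptyset$, write $u_j=q_ju_j'$ for $j\in J'$, where $q_j$ is the monic greatest common divisor of the entries of $u_j$. Then $u'_j$ has degree $e_j'=e_j-\deg q_j$ and leading coefficient $s(p_j)$. We have $e'_j\geq 1$, because $F(s(p_j))=0$ while $F(u_j')\neq 0$. Partition $P'$ by the degrees of the $q_j$, and map each piece to the space of the $(q_j)_{j\in J'}$. The nonempty fibers are spaces $U(\Gamma_\Delta,J')$ with tail degrees $e'_j$. As we are outside $U$, either $\Delta$ is nonempty or some $e_j'<e_j$. So the induction hypothesis applies, and by Lemma \ref{formal},
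$$\nu(P')\geq\rho+v(\Gamma_\Delta)+4|J'|.$$
Together with \eqref{detached}, this proves \eqref{fiber}.
\end{proof}

From now on $\ol{M}_{g,m}(X,d)$ denotes the coarse moduli space of stable maps whose degree in $\PP^n$ is $d$. It is projective (\cite{fultonpan}).

\begin{theorem}\label{main}
Let $X\subset\PP^n$ be the zero set of any $c$ forms of positive degrees $k_1,\dots,k_c$ with $\sum k_i\leq n-2$. Let $g\geq 1$, and let $\rho$ be as in Notation 1. Then for all $m$ and $d$, the restriction map
$$H^i(\ol{M}_{g,m}(\PP^n,d),\QQ)\to H^i(\ol{M}_{g,m}(X,d),\QQ)$$
is bijective for $i<\rho$ and injective for $i=\rho$.

If $2g-2+m>0$, the same holds after replacing both spaces by the preimages of any closed subvariety of $\ol{M}_{g,m}$.
\end{theorem}

\begin{proof}
We may assume $\rho\geq 0$. Let $\Omega$ be the complement of the smaller space in the larger one. By \eqref{pair}, we must show that $\nu(\Omega)\geq\rho+1$. Suppose first that $2g-2+m>0$.

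A stable map $f$ determines a prestable marked curve $\widehat C$ with the line bundle $L=f^*\cO(1)$. The pairs which occur lie in an algebraic stack of finite type. Such a stack has a finite partition into locally closed substacks which are gerbes over algebraic spaces (\cite{lmb}, Th\'eor\`eme 11.5). By Lemma \ref{formal}(1) and (2), it is enough to prove the bound for the locus in $\Omega$ where the isomorphism class of the marked pair $(\widehat C,L)$ is fixed. If nonempty, this locus is $\widehat U/A$. Here $\widehat U$ is the set of tuples $s\in H^0(\widehat C,L)^{\oplus(n+1)}$ without common zeros and with $F(s)\neq 0$, and $A$ is the automorphism group of the marked pair. The action is proper, because the stack of stable maps is separated.

Call a component of $\widehat C$ a tail if it is smooth and rational with exactly one special point, that is, one node or marking. Let $I$ be the set of tails, and let $C$ be the union of the other components. Let $\cB$ be the set of smooth rational components with exactly two special points, and take these points as their ends. By stability, $L$ has positive degree on the tails and on the members of $\cB$. So $\Gamma=(C,L|_C,\cB)$ is a framed curve, and $I$ defines a set of tails on it.

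Since $2g-2+m>0$, every component outside $I\cup\cB$ has only finitely many automorphisms fixing its special points. Hence the identity component of $A$ is $A^0=\TT(\Gamma)\times\Aff^{I}$. The group $H^*_c(\widehat U/A)$ is the $A/A^0$-invariant part of $H^*_c(\widehat U/A^0)$. By Lemma \ref{groups}(1), it therefore suffices to prove
\begin{equation}\label{upstairs}
\nu(\widehat U)\geq\rho+1+v(\Gamma)+3|I|.
\end{equation}

Consider a tail of degree $e$ on which no condition involving $F$ is imposed. The tuples of sections of $\cO_{\PP^1}(e)$ without common zeros map to $\CC^{n+1}\setminus\{0\}$ by evaluation at the node. This map is $GL_{n+1}$-equivariant, so it is a fiber bundle over a simply connected base, and its direct image sheaves are constant. The group $\Aff$ acts properly on its fibers, since the stack of one-pointed stable maps of genus zero is separated. So the fibers have $\nu\geq 3$. By base change and Lemma \ref{formal}(2), adding such a tail to any family of tuples without common zeros raises $\nu$ by at least $3$.

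Now write $\widehat U=U_1\sqcup U_2$, where $F(s|_C)\neq 0$ on $U_1$ and $F(s|_C)=0$ on $U_2$. The set $U_1$ is obtained from $U(\Gamma,\emptyset)$ by adding all the tails with no condition. By Proposition \ref{key},
$$\nu(U_1)\geq\rho+1+v(\Gamma)+3|I|.$$
The set $U_2$ is covered by the open subsets $O_j$, $j\in I$, on which $F(s)$ is nonzero on the tail $j$. For $\emptyset\neq J\subset I$, the intersection $O_J$ is obtained from $U(\Gamma,J)$ by adding the tails in $I\setminus J$ with no condition. By Proposition \ref{key},
$$\nu(O_J)\geq\rho+v(\Gamma)+4|J|+3(|I|-|J|)=\rho+v(\Gamma)+3|I|+|J|.$$
Lemma \ref{formal}(4) gives $\nu(U_2)\geq\rho+1+v(\Gamma)+3|I|$. This proves \eqref{upstairs}.

There remains the case $(g,m)=(1,0)$, in which $d\geq 1$. Let $\Omega'$ be the corresponding complement for $m=1$. On the level of stacks, the forgetful map $\pi:\Omega'\to\Omega$ is the universal curve. Let $\eta$ be the pullback of the hyperplane class by evaluation. Integration along the fibers gives $\pi_*(\pi^*\alpha\cdot\eta)=d\,\alpha$ for $\alpha\in H^*_c(\Omega)$. So $\pi^*$ is injective, and $\nu(\Omega)\geq\nu(\Omega')\geq\rho+1$.
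\end{proof}

\begin{corollary}\label{connected}
If $\rho\geq 1$, then $\ol{M}_{g,m}(X,d)$ is nonempty and connected for all $m\geq 0$ and $d\geq 1$. In particular this holds for every hypersurface of degree $k$ with
$$2\leq k\leq n-2\quad\text{and}\quad(g+2)k\leq 3n+g-2.$$
\end{corollary}

\begin{proof}
The space $\ol{M}_{g,m}(\PP^n,d)$ is nonempty and connected by \cite{kimpan}. Apply Theorem \ref{main} with $i=0$, and use \eqref{simple}.
\end{proof}

\subsection*{The case of hypersurfaces}

For a hypersurface of degree $k$, the second term of \eqref{simple} is $3n-(g+2)k+g-1$. We show that the Lefschetz property fails soon after this degree, even for smooth hypersurfaces.

\begin{theorem}\label{sharp}
Let $g\geq 1$ and $2g+4\leq k\leq n-2$, and put
$$D=3n-(g+2)k+\frac{g^2+9g}{2}-2.$$
\begin{enumerate}
\item If $D\leq 0$, there is a smooth hypersurface $X\subset\PP^n$ of degree $k$ for which $\ol{M}_{g,0}(X,g+2)$ is disconnected.
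\item If $D>0$, there is a smooth hypersurface $X\subset\PP^n$ of degree $k$ for which
$$H^i(\ol{M}_{g,0}(\PP^n,g+2),\QQ)\to H^i(\ol{M}_{g,0}(X,g+2),\QQ)$$
fails to be bijective for $i=D$ or for $i=D+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Part I: A local model.} Put $e=g+2$. Let $\Lambda\subset\PP^n$ be the plane $x_3=\dots=x_n=0$, and let $S_a$ be the space of forms of degree $a$ in $x_0,x_1,x_2$. A general line bundle of degree $e$ on a general curve of genus $g$ has $h^0=3$, and maps the curve birationally onto a nodal plane curve (\cite{eisenbudharris}). Let $f$ be such a map to $\Lambda$, and let $G\in S_e$ be the equation of its image. The image has $\binom g2$ nodes.

By semicontinuity of $h^0$, every stable map to $\PP^n$ near $f$ also has a planar image. So a neighborhood $V$ of $f$ in $\ol{M}_{g,0}(\PP^n,e)$ is identified with an open set in the variety of pairs consisting of a plane and a nodal curve of degree $e$ and genus $g$ in it. We use two classical facts about nodal plane curves (\cite{sernesi}, \S 4.7). The nodes of an irreducible curve of degree $e$ impose independent conditions on forms of degree at least $e-3$. The Severi variety is smooth at $G$, with tangent space
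$$\Theta=\{\dot G\in S_e/\CC G:\ \dot G\text{ vanishes at the nodes}\}.$$
Thus $V$ is smooth. Its tangent space at $f$ is $S_1^{\oplus(n-2)}\oplus\Theta$, where $(\ell_3,\dots,\ell_n)$ moves $\Lambda$ to the plane $x_i=\ell_i$.

A form $F$ of degree $k$ gives a section $\sigma_F$ of the vector bundle on $V$ whose fiber at $f$ is $S_k/GS_{k-e}$. Its zero set is $V\cap\ol{M}_{g,0}(X,e)$. We take
$$F=GQ+\sum_{i=3}^nx_iA_i+\sum_{3\leq i\leq j\leq n}x_ix_jA_{ij}.$$
Here $Q\in S_{k-e}$ is general, the $A_i\in S_{k-1}$ will be chosen below, and the $A_{ij}$ are then taken to be general forms of degree $k-2$ in all the variables. We have $\sigma_F(f)=0$, and the differential at $f$ is
$$d\sigma_F(\ell,\dot G)=\sum_i\ell_iA_i-\dot GQ\pmod G.$$

The curve $Q=0$ is smooth, avoids the nodes, and meets $G=0$ transversally. Let $\Pi$ be the singular set of $GQ=0$. It consists of the nodes and of $e(k-e)$ intersection points, so
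$$|\Pi|=e(k-e)+\binom g2=3(n-2)-D.$$
Fix homogeneous coordinates for these points. The evaluation map $S_a\to\CC^\Pi$ is surjective for $a\geq k-2$. Indeed, a complete intersection of type $(e,k-e)$ imposes independent conditions in these degrees, and the values at the nodes can then be adjusted by multiples of $Q$. By Noether's theorem, the kernel of $S_k/GS_{k-e}\to\CC^\Pi$ is $Q\,\Theta\cong\Theta$. Hence the kernel and cokernel of $d\sigma_F$ are identified with those of
$$\mu:S_1^{\oplus(n-2)}\to\CC^\Pi,\qquad\mu(\ell)=\sum_i\ell_iA_i|_\Pi.$$

No three points of $\Pi$ are collinear, unless all three are nodes. To see this, note that collinear triples on $G=0$ vary in dimension at most two, pairs collinear with a given node vary in dimension at most one, and only finitely many points of $G=0$ are collinear with two nodes. Passing through them imposes three, two and one conditions on $Q$ respectively, since $\deg Q\geq e\geq 3$. There are at least $e^2>\binom g2+4$ points of $\Pi$ which are not nodes. So we can order $\Pi$ in such a way that the first four points are not nodes and no two nodes are consecutive.

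Given a partition $\Pi=\Pi_3\sqcup\dots\sqcup\Pi_n$, with empty parts allowed, choose $A_i$ with value $1$ on $\Pi_i$ and $0$ on the rest of $\Pi$. Then $\mu$ is the direct sum of the evaluation maps $S_1\to\CC^{\Pi_i}$. The resulting hypersurface $X$ is smooth outside $\Lambda$ by Bertini's theorem. A singular point on $\Lambda$ would be a point of $\Pi$ at which all the $A_i$ vanish, and there is none. So $X$ is smooth.

\textbf{Part II: The case $D\leq 0$.} Here $|\Pi|\geq 3(n-2)$, so we can choose the partition with three consecutive points in every part. Then $\mu$ is injective, and $f$ is an isolated point of $\ol{M}_{g,0}(X,e)$. It is not the only point. Indeed, $X$ contains a line because $k\leq 2n-3$, and there are stable maps of genus $g$ and degree $e$ onto this line. This proves (1).

\textbf{Part III: The case $D>0$.} Now $|\Pi|-4\leq 3(n-3)$. Let $\Pi_3$ consist of the first four points, and let every other part consist of at most three consecutive points. Then $\mu$ has corank one, and its kernel has dimension $D+1$. A functional $\lambda$ on $\CC^\Pi$ whose kernel is the image of $\mu$ has support exactly $\Pi_3$.

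The Hessian of $\sigma_F$ at $f$ is a quadratic form on $\ker\mu$ with values in the cokernel. Since $\sigma_F$ is linear in $F$, it has the form
$$q_0(\ell)+\sum_{i\leq j}\lambda\big(\ell_i\ell_jA_{ij}|_\Pi\big),$$
where $q_0$ does not depend on the $A_{ij}$. As the $A_{ij}$ vary, the second term runs through a linear system of quadrics on $\PP(\ker\mu)$. This system has no base points: if $\lambda(\ell_i^2A|_\Pi)=0$ for all $A\in S_{k-2}$, then $\ell_i$ vanishes on $\Pi_3$, and so $\ell_i=0$. By Bertini's theorem the system contains a nondegenerate form. Adding a large multiple of this form to $q_0$, we see that the Hessian is nondegenerate for general $A_{ij}$.

Choose a form $F'$ of degree $k$ with $\lambda(F'|_\Pi)\neq 0$. For $t$ in a small disc, the hypersurface $X_t=\{F+tF'=0\}$ is smooth, and the spaces $M_t=\ol{M}_{g,0}(X_t,e)$ form a proper family. Near $(f,0)$ the total space is smooth of dimension $D+1$, and $t$ has a nondegenerate critical point there. Let $\phi$ be the complex of vanishing cycles on $M_0$, normalized so that its stalks compute the reduced cohomology of the Milnor fibers. Near $f$, it is a skyscraper sheaf of rank one in degree $D$. This skyscraper is a direct summand of $\phi$, so $\mathbb H^D(M_0,\phi)\neq 0$.

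For small $t\neq 0$ there is an exact sequence (\cite{dimca}, \S 4.2)
$$H^D(M_0)\to H^D(M_t)\to\mathbb H^D(M_0,\phi)\to H^{D+1}(M_0)\to H^{D+1}(M_t).$$
Its first and last maps commute with restriction from $\ol{M}_{g,0}(\PP^n,e)$. If restriction were bijective in degrees $D$ and $D+1$ for both $X_0$ and $X_t$, these two maps would be bijective and $\mathbb H^D(M_0,\phi)$ would vanish. So (2) holds for $X_0$ or for $X_t$.
\end{proof}

\begin{corollary}\label{optimal}
Let $g\geq 1$ and $3\leq k\leq n-2$. Let $b\geq 0$ be the largest integer such that the restriction map is bijective in all degrees $i<b$, for all $m$ and $d$ and all smooth hypersurfaces of degree $k$ in $\PP^n$. Then
$$b=\max\big\{0,\ \min\{n,\ 3n-(g+2)k\}\big\}+O(g^2),$$
with an absolute implied constant.
\end{corollary}

\begin{proof}
Theorem \ref{main} and \eqref{simple} give the lower bound. Since $\ol{M}_{g,1}(X,0)=\ol{M}_{g,1}\times X$ and $X$ has nonzero primitive cohomology, $b\leq n-1$. If $k\geq 2g+4$, Theorem \ref{sharp} also gives $b\leq\max\{0,D+1\}$. If $k<2g+4$, then $3n-(g+2)k\geq n-O(g^2)$, and the bound $b\leq n-1$ suffices.
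\end{proof}

When $k$ is small, the binomial coefficients in the definition of $\delta_r$ allow much larger genera than \eqref{simple} does. We illustrate this for cubics.

\begin{example}
Let $X\subset\PP^n$ be any cubic hypersurface, with $n\geq 5$. Then
$$\delta_r=n(r+1)-\min\left\{\binom{r+3}{3},\ 3r+1+2g\right\}.$$
Let $r_0$ be the least $r$ with $\binom{r+3}{3}>nr+3$. For $r<r_0$ we have $\delta_r\geq n-3$ in every genus. For $r\geq r_0$ the same inequality holds as soon as
$$2g\leq(n-3)r_0+2.$$
Under this condition $\rho$ takes its largest possible value $n-3=\dim X-2$. As $r_0\sim\sqrt{6n}$, this covers genera up to about $\sqrt{3/2}\;n^{3/2}$.

For $n=5$ we find $r_0=3$. Thus for every cubic fourfold $X$, smooth or not, and for $1\leq g\leq 4$, all the spaces $\ol{M}_{g,m}(X,d)$ with $d\geq 1$ are connected and have the same first Betti number as $\ol{M}_{g,m}(\PP^5,d)$.
\end{example}

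\end{document}
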